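# Facet Complexity of High-Dimensional Convex Sets under the Gaussian Measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** The facet complexity of a convex set in $\mathbb R^n$ is the least number of half-spaces whose intersection agrees with the set up to a given Gaussian probability. For a small constant error, its largest possible value was known only to lie between $\exp(c\sqrt n)$ and $\exp(Cn\log n)$, and De, Nadimpalli and Servedio asked for this gap to be closed. We show that the answer is $\exp(n^{1-o(1)})$. More precisely, $\exp(Cn)$ half-spaces suffice for every convex set, while some symmetric convex set requires $\exp\{n/(\log n)^{C}\}$. We also show that the $\ell_q$ balls have facet complexity $\exp\{\Theta(\sqrt n)\}$ for every fixed $1\le q<\infty$, which answers a second question of the same authors. The constructions rest on exact conditional distributions and Poisson counts of rare exceedances. Consequences for hypothesis testing and learning are given.

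## 1 Introduction

High-dimensional convex sets appear throughout statistics and machine learning as acceptance regions, confidence regions and classifiers. Such a set is easiest to handle when it is described by linear inequalities. When the data are random, the description only has to be correct for most data points, and one would like to know how many inequalities this takes.

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$. An *$N$-polyhedron* is an intersection of at most $N$ closed half-spaces, where $\emptyset$ and $\mathbb R^n$ count as degenerate half-spaces. For a convex set $K$ and $0<\epsilon<1/2$, define
$$
\mathrm{FC}(K,\epsilon)=\min\{N\ge1:\ \gamma(K\triangle P)\le\epsilon\text{ for some $N$-polyhedron }P\},
$$
and let $\mathrm{FC}_n(\epsilon)$ be its supremum over all convex $K\subset\mathbb R^n$. For $1\le q<\infty$ and $\xi\sim N(0,1)$, put
$$
B_q=\Big\{x\in\mathbb R^n:\ \sum_{j=1}^n|x_j|^q\le nE|\xi|^q\Big\}.
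$$
This is the $\ell_q$ ball of Gaussian measure $1/2+o(1)$.

These quantities were introduced by De, Nadimpalli and Servedio (2024). For a small constant $\epsilon$, their results fall into three groups.

(a) *Arbitrary convex sets.* One has $\log \mathrm{FC}_n(\epsilon)\ge c\sqrt n$. In the other direction, for every $\epsilon$,
$$
\mathrm{FC}_n(\epsilon)\le (n/\epsilon)^{Cn}. \tag{1.1}
$$

(b) *The Euclidean ball.* Here $\log\mathrm{FC}(B_2,\epsilon)$ has order $\sqrt n$. The upper bound adapts a random polytope of Nazarov (2003).

(c) *Other $\ell_q$ balls.* One has $c\sqrt n\le\log \mathrm{FC}(B_1,\epsilon)\le Cn^{3/4}$. Up to logarithmic factors the upper bound extends to $1<q<2$. For $q>2$ nothing better than (1.1) was obtained.

De, Nadimpalli, O'Donnell and Servedio (2024) later found dimension-free bounds for intersections of half-spaces at bounded distance from the origin. Further work on approximating the Euclidean ball is in Gorodzha, Hoehner and Kur (2026). As far as we know, the bounds in (a) and (c) have not been improved.

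De, Nadimpalli and Servedio (2024, Section 2.3) ask whether the gap in (a) can be closed, and whether $\exp(n^{1-c})$ half-spaces suffice for $B_q$ when $q>2$. This paper answers both questions. We prove
$$
n/(\log n)^{60}\le\log \mathrm{FC}_n(\epsilon)\le C_\epsilon\, n,
$$
which improves both sides of (a), and we show that $\log\mathrm{FC}(B_q,\epsilon)$ has order $\sqrt n$ for every $q$.

One ingredient is related to the method of Cai and Jiang (2012) for the coherence of a random matrix. They observed that the correlation between a spherical random vector and a given vector has an explicit law that does not depend on the given vector. Conditioning then produces independence, and rare exceedances can be counted by a Poisson variable however many vectors there are. We use this idea with random subspaces to build the hard convex set, and a similar Poisson count with random affine functions to build the approximating polyhedra. A second ingredient is a new estimate for replacing a maximum by a soft maximum.

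Section 2 states the results and Section 3 gives two applications. The main tools are presented in Section 4. Section 5 discusses related work and what remains open, and Section 6 contains the proofs. Throughout, $X$ is a standard Gaussian vector, $\|\cdot\|_2$ is the norm of $L^2(\gamma)$, and $c,C$ are positive absolute constants that may change from line to line.

## 2 Growth Rates of the Facet Complexity

We consider arbitrary convex sets first, and then sets defined by a sum over the coordinates.

### 2.1 Arbitrary Convex Sets

**Theorem 1 (Lower Bound).** *There is an absolute constant $\epsilon_0>0$ such that, for all large $n$, some closed origin-symmetric convex set $K\subset\mathbb R^n$ satisfies*
$$
\log\mathrm{FC}(K,\epsilon_0)\ge n/(\log n)^{60}.
$$

Thus the Euclidean ball is far from being the hardest set to approximate. The next result removes the factor $\log n$ from the exponent in (1.1).

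**Theorem 2 (Upper Bound).** *For all $n\ge2$, all convex $K\subset\mathbb R^n$ and all $0<\epsilon<1/2$,*
$$
\log\mathrm{FC}(K,\epsilon)\le C\epsilon^{-8}n .
$$

The two theorems together determine the exponent.

**Corollary 2.1.** *For every fixed $\epsilon\in(0,\epsilon_0]$, $\ \log\log\mathrm{FC}_n(\epsilon)=\log n+O(\log\log n)$.*

### 2.2 Sets Defined by Sums

**Theorem 3 (Additive Case).**

(i) *Let $\psi:\mathbb R\to\mathbb R$ be convex with $E\psi(\xi)^2<\infty$, and let $0<\epsilon<1/2$. There is a constant $C_{\psi,\epsilon}$ such that, for all large $n$ and all $t\in\mathbb R$, the set $K=\{x:\sum_j\psi(x_j)\le t\}$ satisfies $\log\mathrm{FC}(K,\epsilon)\le C_{\psi,\epsilon}\sqrt n$.*

(ii) *For every $1\le q<\infty$ there is $\epsilon_q>0$ such that $\log\mathrm{FC}(B_q,\epsilon)=\Theta(\sqrt n)$ for each fixed $\epsilon\in(0,\epsilon_q]$.*

## 3 Applications

Suppose we observe a vector from $N(\mu,\mathbf I_n)$ and test $\mu=0$. A max-type test based on $N$ linear statistics has an $N$-polyhedron as its acceptance region. By Theorem 3, every sum-type test based on $\sum_j\psi(x_j)$ agrees, with null probability at least $1-\epsilon$, with a max-type test that has $\log N=O(\sqrt n)$. By the Cauchy–Schwarz inequality, their powers at $\mu$ differ by at most $\sqrt\epsilon\, e^{|\mu|^2/2}$. Theorem 1 shows that a general test with a convex acceptance region has no such representation.

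In learning theory, Klivans, O'Donnell and Servedio (2008) showed that convex sets can be learned under $\gamma$ to constant accuracy in time $n^{O(\sqrt n)}$. Their algorithm outputs a set that need not be convex. De, Nadimpalli and Servedio (2024) raised the possibility of a comparably fast algorithm that outputs an intersection of half-spaces. Theorem 1 excludes this if the half-spaces are to be listed, since the list alone can have length $\exp(n^{1-o(1)})$.

## 4 Technical Tools: Conditional Laws and Soft Maxima

The first tool is a classical fact. For $k=1$ it gives the law of the uncentered correlation coefficient used by Cai and Jiang (2012).

**Lemma 4.1.** *Let $U$ consist of the first $k<n$ rows of a Haar orthogonal $n\times n$ matrix. For every $x\ne0$, the variable $|Ux|^2/|x|^2$ has the $\mathrm{Beta}(k/2,(n-k)/2)$ law. It is independent of $Ux/|Ux|$, which is uniform on the unit sphere.*

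The set in Theorem 1 imposes the same rarely violated constraint on $U_1x,\dots,U_Mx$ for independent copies of $U$. By Lemma 4.1, the number of violations at $x$ is binomial with a parameter depending only on $|x|$. We choose $M$ so that this count is in the Poisson regime.

The second tool produces polyhedra. It comes from a random maximum whose error at $x$ has, apart from a truncation, the same Gumbel law for every $x$.

**Lemma 4.2.** *Let $\ell$ be a random function on $\mathbb R^k$, independent of $X$, that is a maximum of at most $Q$ affine functions. Suppose that $F(x)=\log Ee^{\ell(x)}$ is finite, and put*
$$
\rho(x)=e^{\ell(x)-F(x)},\qquad \mathcal I=E[\rho(X)\log\rho(X)].
$$
*If $\mathcal I<\infty$ and $0<\delta\le1/20$, there is a maximum $f$ of at most $3Q\delta^{-1}e^{(\mathcal I+1)/\delta}$ affine functions such that*
$$
\gamma\{|f-F|>\log(1/\delta)\}\le12\delta .
$$

The third tool goes from a maximum to a soft maximum. At temperature $\tau$ the usual error bound is $\tau\log N$. After a change of intercepts, the square root of $\log N$ is enough.

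**Lemma 4.3.** *Let $f(x)=\max_{i\le N}(\langle v_i,x\rangle-b_i)$ on $\mathbb R^k$ and $L=\log(eN)$. For every $\tau>0$ there are $c_1,\dots,c_N$ such that*
$$
\Big\|\tau\log\sum_{i=1}^N e^{(\langle v_i,\cdot\rangle-c_i)/\tau}-f\Big\|_2\le4\tau\sqrt L .
$$

**Remark 4.1.** Lemma 4.3 lets us describe an $N$-polyhedron in $\mathbb R^n$ by a soft maximum whose slopes have Gaussian width $O(\sqrt{nL})$. If $L\gg n$, this width is smaller than $L$, and Lemma 4.2 reduces the number of facets. If $L$ is well below $n$, the width is also well below $n$, and this forces the polyhedron to be almost uncorrelated with a generic polynomial of high degree. These two observations lead to Theorems 2 and 1.

## 5 Discussions

The earlier lower bounds cannot go much beyond $\exp(\sqrt n)$. Some use counting, but Klivans, O'Donnell and Servedio (2008) show that every convex set is close to a polynomial threshold function of degree $O(\sqrt n)$. Others use sensitivity to noise or dilation, which is at most of order $\sqrt n$ for every convex set. Lemma 6.3 below instead bounds the correlation with multilinear forms. It is similar in spirit to Fourier growth bounds for Boolean circuits, such as those of Tal (2017).

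Several of our devices come from earlier work. The Poisson process in Lemma 4.2 is the spectral representation of de Haan (1984), and its truncation in terms of information follows Li and El Gamal (2018). Soft maxima are standard in Gaussian approximation; see Chernozhukov, Chetverikov and Kato (2013). Differentiating intercepts in the temperature occurs in entropic optimal transport (Delalande, 2022). Ehrhard's inequality is used as in Paouris and Valettas (2018), and the change of variables in Lemma 6.3 is related to the Wills functional (Vitale, 1996). For Theorem 3, sampling coordinates and the dilation argument are ideas of De, Nadimpalli and Servedio (2024). The improvement comes from replacing their Cramér-type approximation by an exact law.

Our results determine $\log\mathrm{FC}_n(\epsilon)$ up to a power of $\log n$, and we do not know whether it is $o(n)$. The exponents $60$ and $8$ have not been optimized. The set in Theorem 1 is not explicit, and the lower bound is proved only for small constant errors.

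## 6 Proofs

We use the Gaussian Poincaré and logarithmic Sobolev inequalities, and the bound $Ee^{h(X)}\le \exp\{Eh(X)+\mathrm{Lip}(h)^2/2\}$; see Boucheron, Lugosi and Massart (2013). We also use (1.1) and the following results.

- **(F1)** (Ehrhard, 1983.) Let $\Phi$ be the standard normal distribution function. For convex $A,B$ of positive measure and $0<\lambda<1$,
$$\Phi^{-1}(\gamma(\lambda A+(1-\lambda)B))\ge\lambda\Phi^{-1}(\gamma(A))+(1-\lambda)\Phi^{-1}(\gamma(B)).$$
- **(F2)** (Fradelizi, Madiman and Wang, 2016.) If $Y$ has density $e^{-V}$ on $\mathbb R$ with $V$ convex, then $\mathrm{Var}\,V(Y)\le1$.
- **(F3)** (Brascamp and Lieb, 1976.) If moreover $V(y)-y^2/2$ is convex, then $\mathrm{Var}\,u(Y)\le Eu'(Y)^2$ for smooth $u$.
- **(F4)** (Nazarov, 2003; see Chernozhukov, Chetverikov and Kato, 2017.) For unit vectors $u_i$, increasing every $t_i$ by $\eta>0$ increases $\gamma\{x:\langle u_i,x\rangle\le t_i,\ i\le N\}$ by at most $\eta(\sqrt{2\log N}+2)$.

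### 6.1 Technical Results

**Proof of Lemma 4.1.** The vector $Ux$ has the law of the first $k$ coordinates of $|x|X/|X|$. The claims follow because the length and direction of a standard Gaussian vector are independent. ∎

**Proof of Lemma 4.2.** Put $\Lambda=\delta^{-1}e^{(\mathcal I+1)/\delta}$. Let $\{\Gamma_a\}$ be a unit-rate Poisson process on $[0,\Lambda]$, marked by independent copies $\ell_a$ of $\ell$. Set $f=\max_a(\ell_a-\log\Gamma_a)$. For fixed $x$ and $y$, the number of $a$ with $\ell_a(x)-\log\Gamma_a>F(x)+y$ is Poisson, and
$$
P\{f(x)-F(x)\le y\}=\exp\{-E\min(\Lambda,\rho(x)e^{-y})\}. \tag{6.1}
$$
Since $E\rho(x)=1$, this gives $P\{f(x)-F(x)>\log(1/\delta)\}\le\delta$.

Next, $E[\rho(X)\log_+\rho(X)]\le\mathcal I+1$, so $E[\rho(X);\rho(X)>\delta\Lambda]\le\delta$. Hence $E[\rho(x);\rho(x)\le\delta\Lambda]\ge1/2$ for all $x$ outside a set of measure at most $2\delta$. For such $x$, (6.1) yields
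$$
P\{f(x)-F(x)\le-\log(1/\delta)\}\le e^{-1/(2\delta)}\le\delta .
$$
The expected measure of $\{|f-F|>\log(1/\delta)\}$ is therefore at most $4\delta$. By Markov's inequality, some realization makes this measure at most $12\delta$ and has at most $3\Lambda$ points. ∎

The following lemma is the main step toward Lemma 4.3.

**Lemma 6.1.** *Let $\pi:\mathbb R^k\to(0,1]$ be log-concave, $p=E\pi(X)$ and $d\mu=p^{-1}\pi\,d\gamma$. Then $\mathrm{Var}_\mu(\log\pi)\le5+8\log(1/p)$.*

**Proof.** The function $\Psi=-\log\pi$ is convex and nonnegative. By (F1), the set $\{(y,s):y\le\Phi^{-1}(\gamma\{\Psi\le s\})\}$ is convex. It is the epigraph of a convex function $g\ge0$ on $\mathbb R$, and $g(\xi)$ has the same law as $\Psi(X)$. So the law of $\Psi$ under $\mu$ is that of $g(Y)$, where $Y$ has density $e^{-g(y)-y^2/2}/(p\sqrt{2\pi})$. By (F2) and (F3),
$$
\mathrm{Var}\,g(Y)\le2\,\mathrm{Var}\{g(Y)+Y^2/2\}+2\,\mathrm{Var}(Y^2/2)\le2+2EY^2 .
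$$
Finally, $\exp(EY^2/4)\le Ee^{Y^2/4}\le\sqrt2/p$. ∎

**Proof of Lemma 4.3.** For $t>0$ and $c\in\mathbb R^N$, define
$$
f_{t,c}(x)=t\log\sum_ie^{(\langle v_i,x\rangle-c_i)/t},\qquad
\pi_i(x)=e^{(\langle v_i,x\rangle-c_i-f_{t,c}(x))/t}.
$$
The $\pi_i$ are log-concave and sum to one. Put $p_i=E\pi_i(X)$ and $s_i(t,c)=-E[\pi_i\log\pi_i]/p_i$. With $t_0=\tau/\sqrt L$, consider the system
$$
c_i'(t)=s_i(t,c(t)),\qquad c_i(t_0)=b_i,\qquad t_0\le t\le\tau .
$$
The functions $s_i$ are continuous. Two applications of Jensen's inequality give $0\le s_i\le\log(1/p_i)\le-E\log\pi_i(X)$. The last quantity grows at most linearly in $c$, uniformly for $t\in[t_0,\tau]$. So the system has a solution on the whole interval. Along it,
$$
\frac d{dt}f_{t,c(t)}(x)=\sum_i\pi_i(x)\{-\log\pi_i(x)-s_i\}.
$$
By Jensen's inequality and Lemma 6.1,
$$
\Big\|\frac d{dt}f_{t,c(t)}\Big\|_2^2\le\sum_iE[\pi_i(\log\pi_i+s_i)^2]\le\sum_ip_i\Big(5+8\log\frac1{p_i}\Big)\le8L .
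$$
Also $|f_{t_0,b}-f|\le t_0\log N\le\tau\sqrt L$. Integrating over $t$ and using Minkowski's inequality completes the proof. ∎

**Lemma 6.2.** *Let $1/k\le\delta\le1/20$, let $P\subset\mathbb R^k$ be an $N$-polyhedron with $\gamma(P)\ge\delta$, and put $L=\log(eN)$. There is a function $F(x)=\log\sum_{i=1}^Ne^{\langle w_i,x\rangle-c_i}$ with the following properties.*

(i) *Outside a set of measure at most $C\delta$, we have $F<-\log(1/\delta)$ on $P$ and $F>\log(1/\delta)$ off $P$.*

(ii) $E\max(0,\langle w_1,X\rangle,\dots,\langle w_N,X\rangle)\le 24\,\delta^{-3}\sqrt{kL}$.

**Proof.** The case $P=\mathbb R^k$ is trivial, so write $P=\{x:\langle u_i,x\rangle\le t_i,\ i\le N\}$ with $|u_i|=1$. Let $z=E[X\mid X\in P]$. By the Cauchy–Schwarz inequality, $|z|\le\delta^{-1/2}\le\sqrt k$. Given $X\in P$, the variable $t_i-\langle u_i,X\rangle$ is nonnegative with density at most $1/(\delta\sqrt{2\pi})$. Its mean $t_i-\langle u_i,z\rangle$ is therefore at least $\delta$. Set
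$$
v_i=\frac{u_i}{t_i-\langle u_i,z\rangle},\qquad f(x)=\max_i\langle v_i,x-z\rangle-1 .
$$
Then $P=\{f\le0\}$. The function $h(x)=\max(0,\max_i\langle v_i,x\rangle)$ is $\delta^{-1}$-Lipschitz and is at most $1+\delta^{-3/2}$ on $P$. By the Poincaré inequality,
$$
Eh(X)\le E[h(X)\mid X\in P]+\{\mathrm{Var}\,h(X)/\delta\}^{1/2}\le3\delta^{-3/2}. \tag{6.2}
$$

Let $\eta=\delta/\sqrt k$. We have $\{f\le\pm\eta\}=z+(1\pm\eta)(P-z)$. The relative entropy of the law of $z+(X-z)/(1\pm\eta)$ with respect to $\gamma$ is at most $C\eta^2(k+|z|^2)\le C\delta^2$. Pinsker's inequality gives $\gamma\{-\eta<f\le\eta\}\le C\delta$.

Apply Lemma 4.3 with $\tau=\eta\sqrt\delta/(8\sqrt L)$, and write the resulting soft maximum as $\tau F$, so that $w_i=v_i/\tau$. By Chebyshev's inequality, $\gamma\{|\tau F-f|>\eta/2\}\le\delta$. Since $\eta/(2\tau)=4\sqrt{L/\delta}>\log(1/\delta)$, we obtain (i). Dividing (6.2) by $\tau$ gives (ii). ∎

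For a real $r$-linear form $T$ on $\mathbb R^k$, let $\|T\|$ be its supremum over $r$-tuples of real unit vectors. We extend $T$ to $\mathbb C^k$ by linearity.

**Lemma 6.3.** *Let $w_0=0$ and $w_1,\dots,w_N\in\mathbb R^k$ satisfy $E\max_{0\le i\le N}\langle w_i,X\rangle\le J$, where $J>0$. For real $c_0,\dots,c_N$, put*
$$
G(x)=\log\sum_{i=0}^Ne^{\langle w_i,x\rangle-c_i},\qquad\pi_i(x)=e^{\langle w_i,x\rangle-c_i-G(x)} .
$$
*Let $Z=X+\sqrt{-1}\,Y$, where $Y$ is an independent copy of $X$, and let $L=\log(eN)$. Then*
$$
|E[\pi_0(X)\,T(Z,\dots,Z)]|\le\|T\|\,\{Cr^3(J+L)\}^{r/2}.
$$

**Proof.** *Step 1: an identity.* Given $(X,Y)$, let $A_0,A_1,\dots,A_r$ be independent labels with law $(\pi_i(X))_i$. Let $\Pi_j$ be the orthogonal projection onto the span of $w_{A_1},\dots,w_{A_j}$, with $\Pi_0=0$, and write $\Pi_j^\perp=\mathbf I-\Pi_j$. We claim that
$$
E[\pi_0(X)T(Z,\dots,Z)]=\sum_{S\subset\{1,\dots,r\}}(-1)^{|S|}|S|!\;E[\pi_0(X)\,T(y_1^S,\dots,y_r^S)], \tag{6.3}
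$$
where, with $j=|S\cap\{1,\dots,m-1\}|$,
$$
y_m^S=\Pi_j^\perp w_{A_{j+1}}\ \text{ if } m\in S,\qquad y_m^S=\Pi_jZ\ \text{ if }m\notin S .
$$

Let $u$ be a polynomial on $\mathbb C^k$ and let $\rho$ be smooth and bounded with bounded gradient. Gaussian integration by parts gives, for $v\in\mathbb R^k$,
$$
E[(v^TZ)\,\rho(X)u(Z)]=E[\partial_v\rho(X)\,u(Z)], \tag{6.4}
$$
because the derivatives of $u$ coming from $X$ and from $Y$ cancel.

Treat the $r$ arguments of $T$ from left to right. Suppose that $j$ labels have been introduced when argument $m$ is reached, and fix their values $i_1,\dots,i_j$. The corresponding term has weight $\rho=\pi_0\pi_{i_1}\cdots\pi_{i_j}$, and every argument of $T$ is constant or linear in $Z$. Split argument $m$ as $\Pi_jZ+\Pi_j^\perp Z$. Keep the first part and apply (6.4) to the second. This replaces $\rho\,\Pi_j^\perp Z$ by $\Pi_j^\perp\nabla\rho$. Now $\nabla\log\pi_i=w_i-\sum_l\pi_lw_l$, and $\Pi_j^\perp$ annihilates $w_0,w_{i_1},\dots,w_{i_j}$. Hence
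$$
\Pi_j^\perp\nabla\rho=-(j+1)\,\rho\sum_l\pi_l\,\Pi_j^\perp w_l .
$$
This introduces the label $A_{j+1}$ and the factor $-(j+1)$. After $r$ steps we obtain (6.3).

*Step 2: volumes.* If $|S|=s$, then $\prod_{m\in S}|y_m^S|$ is the volume $V_s$ of the parallelepiped spanned by $w_{A_1},\dots,w_{A_s}$. The matrix $\Sigma=\nabla^2G(X)$ is the conditional covariance of $w_{A_0}$. Let $e_s(\Sigma)$ be the sum of its principal minors of order $s$. Since $w_0=0$, restriction to the event $A_0=0$ gives
$$
E[\pi_0(X)V_s^2]\le E\,\mathrm{vol}(w_{A_1}-w_{A_0},\dots,w_{A_s}-w_{A_0})^2=(s+1)!\,Ee_s(\Sigma).
$$
For the equality, expand the squared volume by the Cauchy–Binet formula. For each choice of $s$ coordinates, apply the identity $E\det(a_0,\dots,a_s)^2=(s+1)!\det Ea_0a_0^T$ conditionally on $X$. Here $a_l$ consists of a $1$ followed by the chosen coordinates of $w_{A_l}$.

Let $h(x)=\max_i\langle w_i,x\rangle$ and let $\phi$ be the density of $\gamma$. Since $G$ is convex, $x\mapsto y=x+\nabla G(x)/J$ is a diffeomorphism. As $\nabla G(x)$ lies in the convex hull of the $w_i$, we have $\phi(x)\le\phi(y)e^{h(y)/J}$. Also $\mathrm{Lip}(h)\le\sqrt{2\pi}J$, because $J\ge E\langle w_i,X\rangle_+=|w_i|/\sqrt{2\pi}$. Changing variables,
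$$
E\det(\mathbf I+\Sigma/J)\le Ee^{h(X)/J}\le C .
$$
The determinant equals $\sum_sJ^{-s}e_s(\Sigma)$, and all terms are nonnegative. Thus $E[\pi_0(X)V_s^2]\le C(s+1)!\,J^s$.

*Step 3: conclusion.* Let $\Xi$ be the maximum of $|\Pi X|+|\Pi Y|$ over the projections $\Pi$ onto spans of $r$-tuples of the $w_i$. There are at most $e^{rL}$ of these, so $Ee^{\Xi^2/8}\le2^re^{rL}$. It follows that $(E\Xi^{2r})^{1/(2r)}\le C\sqrt{rL}$. By the Cauchy–Schwarz inequality, a term of (6.3) with $|S|=s$ has modulus at most
$$
s!\,\|T\|\,E[\pi_0(X)V_s\,\Xi^{r-s}]\le s!\,\|T\|\,\{C(s+1)!\,J^s\}^{1/2}(C\sqrt{rL})^{r-s}.
$$
Summing the $2^r$ terms proves the lemma. ∎

### 6.2 Proofs for Results in Section 2.1

For Theorem 1, let $n$ be large and set
$$
r=2\lceil\log n\rceil,\qquad d=\lfloor n/r^7\rfloor,\qquad k=rd,\qquad b=r^3\sqrt k\le\sqrt n .
$$
Split $y\in\mathbb R^k$ into blocks $y^{(1)},\dots,y^{(r)}\in\mathbb R^d$. For signs $\varepsilon_a=\pm1$, define
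$$
T(y_1,\dots,y_r)=d^{-r/2}\sum_{a\in\{1,\dots,d\}^r}\varepsilon_a\prod_{m=1}^r(y_m^{(m)})_{a_m},\qquad H(y)=T(y,\dots,y).
$$
Then $EH(X)^2=1$. Since the blocks of $Y$ are independent and centered, $E[T(Z,\dots,Z)\mid X]=H(X)$.

Let $\theta$ be uniform on the sphere of radius $\sqrt k$. Changing the sign of one block shows that $H(\theta)$ is symmetric. Also $EH(\theta)^2=k^r/E|X|^{2r}\to1$.

We can choose the signs so that
$$
\beta:=d^{r/2}\|T\|\le C\sqrt{k\log r},\qquad Ee^{H(\theta)^2/4}\le3 . \tag{6.5}
$$
To see this, take independent random signs. The norm $\|T\|$ is at most twice the maximum of $|T|$ over a product of $1/(2r)$-nets of the unit spheres of the blocks. This product can be taken to have at most $(5r)^k$ points, so Hoeffding's inequality gives the first bound with probability at least $0.9$. For fixed $\theta$, $H(\theta)$ is a Rademacher sum of variance $\prod_m(|\theta^{(m)}|^2/d)\le1$, and the average of $e^{H(\theta)^2/4}$ over the signs is at most $\sqrt2$. So the second bound holds with probability greater than $1/2$.

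Fix such signs. By (6.5) and Hölder's inequality, $E|H(\theta)|\ge4c_0$ for an absolute constant $c_0\in(0,1)$.

**Lemma 6.4.** *If $P\subset\mathbb R^k$ is an $N$-polyhedron with $\log N\le n/(\log n)^{60}$, then for every $t>0$,*
$$
|E[H(X);\ X\in P,\ |X|\le t]|\le Cr^{-7/2}.
$$

**Proof.** Put $\delta=r^{-7}$. We first replace the ball by a polyhedron. Apply Lemma 4.2 to $\ell(x)=\sqrt s\langle Y,x\rangle$, with $Y$ standard Gaussian and $s=\delta^{-2}/\sqrt k$. Then $F(x)=s|x|^2/2$ and $\mathcal I=sk/2$. The density of $|X|^2$ is at most $C/\sqrt k$. Hence $\{f\le st^2/2\}$ differs from $\{|x|\le t\}$ on a set of measure at most $C\delta$, and it is defined by at most $\exp(C\delta^{-3}\sqrt k)$ half-spaces.

Its intersection $P'$ with $P$ is an $N'$-polyhedron with
$$
L:=\log(eN')\le2n/(\log n)^{60}\le Ckr^{-54}.
$$
If $\gamma(P')<\delta$, the Cauchy–Schwarz inequality gives the claim. Otherwise take the function $F$ that Lemma 6.2 provides for $P'$, and put $\pi_0=1/(1+e^F)$. By part (i) of that lemma, $\pi_0$ is within $C\sqrt\delta$ in $L^2(\gamma)$ of the indicator of $P\cap\{|x|\le t\}$. By part (ii), Lemma 6.3 applies with $J=24r^{21}\sqrt{kL}\le Ckr^{-6}$. Therefore
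$$
|E\pi_0(X)H(X)|\le\beta\,\{Cr^3(J+L)/d\}^{r/2}\le\beta\,(C/r^2)^{r/2}\le\sqrt\delta .
$$
Since $\|H\|_2=1$, the lemma follows. ∎

**Proof of Theorem 1.** *Step 1: a perturbed ball.* On $\mathbb R^k$ define
$$
g(y)=|y|\{1+b^{-1}H(\sqrt k\,y/|y|)\},\qquad g(0)=0 .
$$
This function is even and positively homogeneous. Let $|y|=\sqrt k$ and let $u\perp y$ be a unit vector. The arithmetic–geometric mean inequality gives $|H(y)|\le\beta$ and
$$
|\partial_u^2H(y)|\le\|T\|\Big(\sum_m|u^{(m)}|\Big)^2\Big(\frac k{r-2}\Big)^{(r-2)/2}\le\frac{e\,r^2\beta}k .
$$
Hence, by (6.5), for large $n$ we have $g(y)>0$ and
$$
\partial_u^2g(y)=\frac1{\sqrt k}+\frac{\sqrt k}b\Big\{\partial_u^2H(y)-\frac{r-1}kH(y)\Big\}\ge\frac1{\sqrt k}\Big(1-\frac{4r^2\beta}b\Big)>0 .
$$
By homogeneity the Hessian of $g$ at $y$ annihilates $y$. So $g$ is convex.

Put $R=\sqrt{k+b}$ and $D=\{g\le R\}$. For $y\neq0$ write $S(y)=b\log(|y|/R)$ and $\theta(y)=\sqrt k\,y/|y|$. Then
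$$
y\in D\iff H(\theta(y))\le b(e^{-S(y)/b}-1), \tag{6.6}
$$
and the right side of this inequality is at least $-S(y)$.

*Step 2: the Poisson regime.* Let $U$ be as in Lemma 4.1. For each $x\ne0$, the direction $\theta(Ux)$ is uniform and independent of $S(Ux)$. Moreover, $S(Ux)$ has density $\nu(s-\Delta(x))$, where $\Delta(x)=b\log(|x|/\sqrt n)$ and $\nu$ does not depend on $x$. On its support, the Beta law gives
$$
(\log\nu)'(s)=-\frac1b\Big\{\frac{(n-k-2)v}{n-v}-k\Big\}=-\frac{n(v-k)-2v}{b(n-v)},\qquad v=R^2e^{2s/b}.
$$
The first expression shows that $\nu$ is log-concave. For bounded $s$ we have $v-k=b(1+o(1))$ and $v=o(n)$, because $k/b^2=r^{-6}$. So $(\log\nu)'\to-1$ uniformly on bounded intervals. With $\kappa=-(\log\nu)'(0)\to1$, we get
$$
\nu(s)\sim\nu(0)e^{-s}\ \text{ uniformly on bounded intervals},\qquad\nu(s)\le\nu(0)e^{-\kappa s}\ \text{ for all }s. \tag{6.7}
$$
Since $\nu$ integrates to one, the first relation forces $\nu(0)\to0$.

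Let $M=\lfloor1/\nu(0)\rfloor$, take independent copies $U_1,\dots,U_M$ of $U$, and set
$$
K=\{x\in\mathbb R^n:\ U_jx\in D\text{ for all }j\le M\}.
$$
This set is closed, convex and symmetric. If $|\Delta(x)|\le1$, then (6.5)–(6.7) give
$$
\lambda(x):=P(Ux\notin D)\le\kappa^{-1}\nu(0)e^{\kappa\Delta(x)}Ee^{\kappa H(\theta)}\le C/M . \tag{6.8}
$$
Because $b\le\sqrt n$, we have $P(|\Delta(X)|\le1)\ge1/2$ for large $n$, and
$$
Ee^{\kappa\Delta(X)}\le E\exp\{\kappa b(|X|-\sqrt n)/\sqrt n\}\le C .
$$
Together with (6.7), the last bound yields
$$
P\{0<S(UX)\le c_0\}\le C/M . \tag{6.9}
$$

*Step 3: a statistic correlated with $K$.* Let $\sigma=R/\sqrt k$ and define
$$
\zeta(y)=H(y/\sigma)\,1\{0<S(y)\le c_0\},\qquad W(x)=\sum_{j=1}^M\zeta(U_jx).
$$
Here $H(y/\sigma)=e^{rS(y)/b}H(\theta(y))$, and the exponential factor lies in $[1,2]$ when $0<S(y)\le c_0$. Given $X$, the terms of $W(X)$ are independent with mean zero. So (6.9) gives $EW^2\le C_1$, where the expectation is over $X$ and the $U_j$.

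For $0<s\le c_0$, the threshold $b(e^{-s/b}-1)$ lies in $[-c_0,0]$. Therefore
$$
E[H(\theta);\ H(\theta)\le b(e^{-s/b}-1)]\le-\tfrac12E|H(\theta)|+c_0\le-c_0 .
$$
By (6.6) and independence, for every fixed $x\ne0$,
$$
E[1_K(x)W(x)]\le-c_0\,M\,P\{0<S(Ux)\le c_0\}\,(1-\lambda(x))^{M-1}.
$$
The right side is never positive. By (6.7) and (6.8), it is at most $-c$ when $|\Delta(x)|\le1$. Thus $E[1_KW]\le-c_1$ for an absolute constant $c_1>0$.

Put $a=c_1/(2C_1)$, and fix a realization of the $U_j$ with
$$
\int_KW\,d\gamma+a\int W^2d\gamma\le-c_1/2 .
$$
Let $\epsilon_0=\min(ac_1,1/4)$. If $\gamma(P\triangle K)\le\epsilon_0$, the inequality $|W|\le aW^2+1/(4a)$ gives
$$
\int_PW\,d\gamma\le\int_KW\,d\gamma+a\int W^2d\gamma+\frac{\epsilon_0}{4a}\le-\frac{c_1}4 . \tag{6.10}
$$

*Step 4: polyhedra are almost uncorrelated with $W$.* Let $P\subset\mathbb R^n$ be an $N$-polyhedron with $\log N\le n/(\log n)^{60}$. Fix $j$ and condition on the component of $X$ in the kernel of $U_j$. Then $U_jX$ is standard Gaussian in $\mathbb R^k$, and $X\in P$ means that $U_jX$ lies in some $N$-polyhedron $P'$. Rescaling in $\mathbb R^k$ gives
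$$
\int_{P'}\zeta\,d\gamma=\int_{P'/\sigma}\omega(|y|)H(y)\,d\gamma(y),
$$
where
$$
\omega(t)=\sigma^ke^{-bt^2/(2k)}\,1\{\sqrt k<t\le\sqrt k\,e^{c_0/b}\}.
$$
On its supporting interval, $\omega$ is decreasing and varies by at most a constant factor. This interval starts at $\sqrt k$ and has length at least $c_0r^{-3}$, so its probability under the $\chi_k$ law is at least $cr^{-3}$. Also $\int\omega(|y|)\,d\gamma(y)$ is the probability in (6.9). It follows that $\sup\omega\le Cr^3/M$.

Now $\omega(|y|)$ is an integral of the indicators $1\{|y|\le t\}$ against a signed measure of total variation $2\sup\omega$. Lemma 6.4 gives $|\int_{P'}\zeta\,d\gamma|\le Cr^{-1/2}/M$. Removing the conditioning and summing over $j$, we obtain
$$
\Big|\int_PW\,d\gamma\Big|\le Cr^{-1/2}.
$$
For large $n$ this is incompatible with (6.10). Hence $\gamma(P\triangle K)>\epsilon_0$. ∎

**Proof of Theorem 2.** Let $1/n\le\delta\le1/20$, let $P\subset\mathbb R^n$ be an $N$-polyhedron, and put $L=\log(eN)$. We claim that there is an $N'$-polyhedron $P'$ with
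$$
\gamma(P\triangle P')\le C\delta,\qquad\log(eN')\le C\delta^{-4}\sqrt{nL}. \tag{6.11}
$$
If $\gamma(P)<\delta$, take $P'=\emptyset$. Otherwise take $F$ from Lemma 6.2, and put $\pi_i(x)=e^{\langle w_i,x\rangle-c_i-F(x)}$ and $p_i=E\pi_i(X)$. Let $\ell$ be the function $\langle w_i,x\rangle-c_i-\log p_i$ with probability $p_i$. Then $\log Ee^{\ell(x)}=F(x)$. The logarithmic Sobolev inequality and integration by parts give
$$
\mathcal I=\sum_iE\Big[\pi_i\log\frac{\pi_i}{p_i}\Big]\le\frac12\sum_iE[\pi_i|w_i-\nabla F|^2]=\frac12E\,\mathrm{tr}\,\nabla^2F(X)=\frac12E\langle X,\nabla F(X)\rangle .
$$
Since $\nabla F$ lies in the convex hull of the $w_i$, Lemma 6.2(ii) yields $\mathcal I\le12\delta^{-3}\sqrt{nL}$. Take $f$ from Lemma 4.2 and set $P'=\{f\le0\}$. Lemma 6.2(i) then proves (6.11).

Define $m(\epsilon)=\epsilon^8n^{-1}\log(e\,\mathrm{FC}_n(\epsilon))$, and let $C_2$ be a large absolute constant. By (1.1), $m^*=\sup_{0<\epsilon<1/2}m(\epsilon)$ is finite, and $m(\epsilon)\le C$ for $\epsilon\le C_2/n$. For larger $\epsilon$, apply (6.11) with $\delta=\epsilon/C_2$ to a polyhedron that approximates $K$ within $\epsilon/2$ using the fewest half-spaces. This gives $m(\epsilon)\le C\sqrt{m(\epsilon/2)}$. Hence $m^*\le C\max(1,\sqrt{m^*})$, and $m^*$ is bounded by an absolute constant. ∎

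### 6.3 Proofs for Results in Section 2.2

**Proof of Theorem 3.** (i) We may assume that $\psi(\xi)$ has standard deviation $\sigma_\psi>0$. Let $0<\eta<\sigma_\psi$. By dominated convergence, $\psi$ is an $L^2(\gamma)$ limit of maxima of finitely many supporting lines. So there are such a maximum $\tilde\psi$, with $Q$ pieces, and a number $\alpha>0$ for which $\chi=(e^{\alpha\tilde\psi}-1)/\alpha$ satisfies $\|\chi-\psi\|_2\le\eta$. In particular $\chi$ is not constant. Let
$$
K'=\Big\{x:\sum_j\chi(x_j)\le t+nE(\chi-\psi)(\xi)\Big\}.
$$
By Chebyshev's inequality and the central limit theorem, uniformly in $t$,
$$
\gamma(K\triangle K')\le\eta+P\Big\{\Big|\sum_j\psi(X_j)-t\Big|\le\sqrt{\eta n}\Big\}\le\eta+\frac{\sqrt\eta}{\sigma_\psi}+o(1).
$$
Fix $\eta$ so that this is at most $\epsilon/2$ for large $n$.

Let $m=\lceil A\sqrt n\rceil$, with $A$ a constant to be chosen. Draw $j_1,\dots,j_m$ independently and uniformly from $\{1,\dots,n\}$, and put $\ell(x)=\alpha\sum_{a=1}^m\tilde\psi(x_{j_a})$. This is a maximum of at most $Q^m$ affine functions, and
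$$
F(x)=\log Ee^{\ell(x)}=m\log\Big\{\frac1n\sum_je^{\alpha\tilde\psi(x_j)}\Big\}.
$$
Thus $K'$ is empty, in which case we are done, or equals $\{F\le y\}$ for some $y$. For fixed $x$ we have $E[\rho(x)\log\rho(x)]\le\log E\rho(x)^2$. Averaging over $x$ and using Jensen's inequality again,
$$
\mathcal I\le m\{\log Ee^{2\alpha\tilde\psi(\xi)}-2\alpha E\tilde\psi(\xi)\}.
$$

Put $\delta=\epsilon/26$. By the delta method, $F(X)/A$ converges after centering to a nondegenerate normal law that does not depend on $A$. We can therefore fix $A$ so that $\gamma\{|F-y|\le\log(1/\delta)\}\le\delta$ for all $y$ and all large $n$. With $f$ from Lemma 4.2, the set $\{f\le y\}$ differs from $K'$ on a set of measure at most $13\delta=\epsilon/2$. It is defined by at most $\exp(C_{\psi,\epsilon}\sqrt n)$ half-spaces.

(ii) The upper bound follows from (i). For the lower bound, put $s=1+n^{-1/2}$. By the central limit theorem, $\gamma(sB_q)-\gamma(B_q)$ tends to a limit $4a>0$ depending only on $q$. The density of $X/s$ with respect to $\gamma$ is bounded in $L^2(\gamma)$, so $\gamma(sA)\le C\gamma(A)^{1/2}$ for every measurable set $A$. Hence, if $\epsilon_q$ is small and $n$ is large, every $N$-polyhedron $P$ with $\gamma(P\triangle B_q)\le\epsilon_q$ satisfies $\gamma(sP)-\gamma(P)\ge2a$.

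Write $P=\{x:\langle u_i,x\rangle\le t_i,\ i\le N\}$ with $|u_i|=1$, and put $t^*=\sqrt{2\log(N/a)}$. Deleting the constraints with $t_i>t^*$ adds at most $a$ to the measure. Increasing the remaining thresholds by $t^*/\sqrt n$ then gives a set containing $sP$. By (F4),
$$
2a\le a+t^*(\sqrt{2\log N}+2)/\sqrt n .
$$
So $\log N$ is at least a positive multiple of $\sqrt n$. ∎
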